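\documentclass[a4paper,oneside]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\sT}{\mathcal T}
\newcommand{\sU}{\mathcal U}
\newcommand{\dd}{\mathrm d}
\newcommand{\intd}[1]{\,\mathrm d#1}
\DeclareMathOperator{\grad}{grad}
\numberwithin{equation}{section}

\begin{document}

\title[Closed free elasticae in Riemannian manifolds]{Closed elastic wires in Riemannian manifolds:\\ Equilibria Without Length Penalization}
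\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension at least two contains infinitely many closed free elasticae which are not geodesics. No symmetry, curvature or nondegeneracy assumption is made, and a length term of arbitrary sign may be added to the energy. As a consequence, every closed Riemannian three-manifold with a free conformal circle action contains infinitely many Willmore tori.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d\geq2$ with a smooth Riemannian metric. We think of a smooth immersion $\gamma\colon\mathbb S^1\to M$ as a thin wire and assign to it the bending energy
\begin{equation}\label{eq:energy}
\sE(\gamma)=\frac12\int_\gamma|\kappa|^2\intd s .
\end{equation}
Here $s$ is arclength, $T=\partial_s\gamma$, and $\kappa=\nabla_sT$ is the curvature vector. For planar wires, this functional goes back to Daniel Bernoulli and Euler. Its systematic study in curved spaces began with Langer and Singer \cite{LS84} and Bryant and Griffiths \cite{BrG}. It is closely tied to surface theory, as Pinkall's construction of Willmore tori from curves in $\mathbb S^2$ shows \cite{Pi}.

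One often adds a multiple of the length $\sL(\gamma)$ to \eqref{eq:energy}. We allow a weight $\lambda\in C^\infty(M)$ of any sign and set
\begin{equation*}
\sE_\lambda(\gamma)=\int_\gamma\Big(\frac12|\kappa|^2+\lambda(\gamma)\Big)\intd s .
\end{equation*}
A \emph{$\lambda$-elastica} is a solution of the Euler--Lagrange equation
\begin{equation}\label{eq:EL}
\nabla_sJ+R(\kappa,T)T+\grad\lambda=0,\qquad J:=\nabla_s\kappa+\Big(\frac32|\kappa|^2-\lambda\Big)T,
\end{equation}
where $R$ is the curvature tensor of $M$. For $\lambda=0$ one speaks of a \emph{free elastica}. Closed geodesics are trivial examples, since they have zero energy. The basic existence question for \eqref{eq:energy} is whether there is any other closed critical curve. In $\RR^d$ there is none, because dilations decrease the energy.

The known examples come from symmetry. The closed free elasticae in $\mathbb S^2$ and $\mathbb H^2$ were found by integrating \eqref{eq:EL}, see \cite{LS84}, \cite{BrG}. For surfaces of revolution and for the complex projective plane, we refer to \cite{BG} and \cite{BGS}.

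For general metrics, the existence theory rests on a control of the length. Langer and Singer \cite{LS87} proved the Palais--Smale condition for constant $\lambda>0$, which gives a closed elastica in each regular homotopy class. Parabolic flows with fixed or penalized length are studied in \cite{Ko} and \cite{Po}. For $\lambda=0$, compactness is lost, and critical points of the penalized energies may become infinitely long as $\lambda\searrow0$, see \cite{Li}. Moreover, a critical point obtained in this way may well be a geodesic. As far as we know, it has remained open whether every closed manifold, or even every closed surface, carries a closed free elastica other than a geodesic.

We show that there are always infinitely many. Two closed curves are called \emph{geometrically distinct} if they do not cover a common closed curve. Let $I_\pm:=\int_0^{\pi/2}(\cos\theta)^{\pm1/2}\intd\theta$.

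\begin{thm}[Existence and multiplicity]\label{thm:main}
For every $\lambda\in C^\infty(M)$, there are infinitely many geometrically distinct closed $\lambda$-elasticae in $M$ which are not geodesics. More precisely, there are a closed geodesic of length $\ell>0$, integers $N_j\to\infty$, and closed $\lambda$-elasticae $\gamma_j$ which, suitably parametrized, converge uniformly to this geodesic and satisfy
\begin{equation}\label{eq:asymp}
\sL(\gamma_j)\to\frac{I_-}{I_+}\,\ell,\qquad \frac{\sE(\gamma_j)}{N_j^2}\to\frac{8I_+^2}{\ell}.
\end{equation}
\end{thm}

The curve $\gamma_j$ oscillates $N_j$ times about the geodesic, and each oscillation resembles one period of Euler's rectangular elastica. This makes it longer than the geodesic by the factor $I_-/I_+\approx2.19$.

The theorem has a consequence for surfaces. By a Willmore surface in a Riemannian three-manifold we mean a critical point of the conformally invariant functional $\int|\mathrm{II}^\circ|^2$, where $\mathrm{II}^\circ$ is the trace-free second fundamental form. The following extends the existence results of Pinkall \cite{Pi} for the round sphere and of Barros \cite{Ba} for Berger spheres.

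\begin{cor}[Willmore tori]\label{cor:willmore}
Every closed Riemannian three-manifold with a free smooth circle action by conformal transformations contains infinitely many immersed Willmore tori.
\end{cor}

To prove Theorem~\ref{thm:main}, we join many short arcs of elastica along a geodesic polygon. The energy of such a chain depends on the vertices and on the directions in which the arcs oscillate. Its leading term is a function of the vertices alone, and the critical points of this term are closed geodesics. The directions enter only at a lower order, through a twist energy. For $d\geq3$ this causes the main difficulty. The set of closed geodesics may be arbitrarily degenerate, and a small gain in the leading term can pay for more twist than the reduction allows. We therefore flatten the leading term away from its almost critical values. Yomdin's quantitative Sard theorem \cite{Yo} shows that the remaining oscillation is small enough to control the twist.

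Several ingredients have well-known predecessors. Variational reductions near a nondegenerate manifold of periodic orbits go back to Weinstein \cite{We}. Solutions of a geometric equation which concentrate along a nondegenerate closed geodesic are constructed, for instance, in \cite{MP}. We replace nondegeneracy by the topological argument of Lyusternik and Fet \cite{LF}, localized in the manner of Gromoll and Meyer \cite{GM} and Conley \cite{Co}. The flattening is modeled on the desingularizing functions of the Kurdyka--\L ojasiewicz inequality, see \cite{Ku}, \cite{BDLM}.

Section~\ref{sec:waves} describes a single oscillation. In Section~\ref{sec:reduction} we assemble oscillations into chains and estimate their energy. Theorem~\ref{thm:main} is proved in Section~\ref{sec:existence}. Section~\ref{sec:further} treats homotopy classes, embeddedness and Corollary~\ref{cor:willmore}. A lemma on geodesic polygons is deferred to Appendix~\ref{sec:app}.

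\section{Short waves}\label{sec:waves}

\subsection{The first variation and nodes}

In a one-parameter family, $\delta$ denotes the velocity of a point or the covariant derivative of a vector. For a variation of an arc with $V=\delta\gamma$, we have $\delta(\dd s)=\langle\nabla_sV,T\rangle\intd s$ and
\begin{equation*}
\delta T=\nabla_sV-\langle\nabla_sV,T\rangle T,\qquad
\delta\kappa=\nabla_s\delta T-\langle\nabla_sV,T\rangle\kappa+R(V,T)T .
\end{equation*}
Two integrations by parts give
\begin{equation}\label{eq:firstvar}
\delta\sE_\lambda=\int\big\langle V,\nabla_sJ+R(\kappa,T)T+\grad\lambda\big\rangle\intd s
+\Big[\langle\kappa,\delta T\rangle-\langle J,V\rangle\Big]_{\mathrm{start}}^{\mathrm{end}} .
\end{equation}
Equation \eqref{eq:EL} is equivalent to the first order system
\begin{equation}\label{eq:system}
\begin{aligned}
\partial_s\gamma&=T,&\qquad \nabla_s\kappa&=J-\big(\langle J,T\rangle+|\kappa|^2\big)T,\\
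\nabla_sT&=\kappa,& \nabla_sJ&=-R(\kappa,T)T-\grad\lambda
\end{aligned}
\end{equation}
with the constraints $|T|=1$, $\langle\kappa,T\rangle=0$ and $\langle J,T\rangle=\frac12|\kappa|^2-\lambda$. These are preserved by \eqref{eq:system}.

We consider states $(x,T,\kappa,J)$ with large $|J|$ and write
\begin{equation*}
\varepsilon:=|J|^{-1/2},\qquad p:=J/|J|,\qquad z:=\langle p,T\rangle .
\end{equation*}
A state is called a \emph{node} if $\langle J,\kappa\rangle=0$ and $|z|$ is small. At a node, we define $e$, $\eta$, $\zeta$ and $q$ by
\begin{equation*}
T=zp+\sqrt{1-z^2}\,e,\qquad \eta:=\sqrt{1-z^2}\,\kappa,\qquad \zeta:=\varepsilon\eta,\qquad q:=z\kappa .
\end{equation*}
Then $p,e$ are orthonormal and $\eta$ is orthogonal to both. In particular, $\eta=0$ if $d=2$. The last constraint reads $z=\frac{|\zeta|^2}{2(1-z^2)}-\varepsilon^2\lambda(x)$, which determines $z$ when $\varepsilon$ and $\zeta$ are small. Thus $(x,J,e,\eta)$ are coordinates for such nodes, and
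\begin{equation}\label{eq:q}
q=f\big(|\zeta|^2,\varepsilon^2\lambda(x)\big)\,\eta\qquad\text{with $f$ smooth and }f(0,0)=0 .
\end{equation}
For a family of nodes, the boundary term in \eqref{eq:firstvar} equals
\begin{equation}\label{eq:boundary}
\langle\eta,\delta e\rangle+\langle q,\delta p\rangle-\langle J,\delta x\rangle .
\end{equation}

\subsection{A single wave}

Set $P:=\sqrt2\,I_-$ and $\alpha_0:=2\sqrt2\,I_+$. Tangent spaces at nearby points are always identified by parallel transport along the shortest geodesic.

\begin{lem}\label{lem:wave}
Let $\varepsilon$ and $|\zeta|$ be small. The solution of \eqref{eq:system} starting at the node $(x,J,e,\eta)$ reaches a node $(x',J',e',\eta')$ after an arclength $\varepsilon S$ with $S$ close to $2P$. We call this arc a \emph{wave}. It satisfies
\begin{align}
\varepsilon^{-1}\exp_x^{-1}x'&=\alpha(|\zeta|)\,p+O(|\zeta|^3+\varepsilon^2),\label{eq:wx}\\
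\varepsilon^2J'&=p+O(\varepsilon^2|\zeta|+\varepsilon^3),\label{eq:wJ}\\
e'&=e+P\zeta+O(|\zeta|^2+\varepsilon^2),\label{eq:we}\\
\varepsilon\,\sE_\lambda(\mathrm{wave})&=\alpha(|\zeta|)+O(\varepsilon^2),\label{eq:wE}\\
|\eta'|&=|\eta|+O(\varepsilon),\label{eq:weta}
\end{align}
where $\alpha(t)=\alpha_0+\frac P4t^2+O(t^4)$ is a smooth even function. The left hand sides of \eqref{eq:wx}--\eqref{eq:wE} are smooth in $(\varepsilon,x,p,e,\zeta)$ up to $\varepsilon=0$. They differ from their values at $\varepsilon=0$ by $\varepsilon^2$ times a smooth function.
\end{lem}

\begin{proof}
\textit{Step 1: The rectangular elastica.}
First let $M=\RR^d$, $\lambda=0$ and $\varepsilon=1$. Then $J=p$ is constant and $\partial_s^2T=p-3\langle p,T\rangle T$. For $\zeta=0$, the solution is
\begin{equation}\label{eq:rect}
T=\cos\theta\,p+\sin\theta\,e,\qquad \gamma(s)=x+\Big(\int_0^s\cos\theta\Big)p-\theta_s\,e,
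\end{equation}
where $\theta_{ss}=-\sin\theta$, $\theta(0)=\frac\pi2$ and $\theta_s(0)=0$. Since $\theta_s^2=2\cos\theta$, the function $\theta$ has period $2P$, and $\int_0^{2P}\cos\theta=\alpha_0$. The state at $s=2P$ is a node, and $\partial_s\langle J,\kappa\rangle=1$ there. By the implicit function theorem, this return to a node persists smoothly under small perturbations of the data and of the equation.\smallskip

\textit{Step 2: Dependence on $\zeta$.}
We stay in the Euclidean case and write $\zeta=tv$ with $|v|=1$. The energy of the wave is $\int\langle p,T\rangle\intd s=\langle p,x'-x\rangle=:\alpha(t)$, which is even in $t$ by symmetry. The bivector $T\wedge\kappa-\gamma\wedge J$ is constant, and $T\wedge\kappa=p\wedge q+e\wedge\eta$ at a node. Hence the component of $x'-x$ orthogonal to $p$ is $q-q'$, and $e'\wedge\eta'=e\wedge\eta$. So $(e',\eta')$ arises from $(e,\eta)$ by a rotation in the plane of $e$ and $v$, through some angle $\Theta(t)$. By \eqref{eq:q}, $q-q'=O(|t|^3)$.

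The $t$-derivative of $\langle T,v\rangle$ at $t=0$ solves $y_{ss}=-3\cos\theta\,y$ with $y(0)=0$ and $y_s(0)=1$. Therefore it equals $y=\frac12(s\sin\theta-\theta_s)$, and $\frac{\dd\Theta}{\dd t}(0)=y(2P)=P$. Finally, \eqref{eq:firstvar} and \eqref{eq:boundary} give $\frac{\dd\alpha}{\dd t}=t\frac{\dd\Theta}{\dd t}-\frac{\dd\alpha}{\dd t}$. This is the asserted expansion of $\alpha$.\smallskip

\textit{Step 3: The influence of curvature.}
Take normal coordinates at $x$ and magnify them by $\varepsilon^{-1}$. The rescaled metric, the rescaled system \eqref{eq:system}, its initial data and radial parallel transport differ from the Euclidean ones with $\lambda=0$ by $\varepsilon^2$ times smooth functions. Smooth dependence on parameters gives all claims, except that the error in \eqref{eq:wJ} is so far only $O(\varepsilon^2)$.

Up to $O(\varepsilon^3)$, this error has two sources. The first is $\varepsilon^2\int R(\kappa,T)T\intd s$. By \eqref{eq:rect}, the integral equals
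\begin{equation*}
R_x(e,p)\int_0^{2P}\theta_s\,(\cos\theta\,p+\sin\theta\,e)\intd s+O(|\zeta|+\varepsilon)=O(|\zeta|+\varepsilon).
\end{equation*}
The second is the holonomy of the loop formed by the wave and the geodesic from $x'$ to $x$. Up to $O(\varepsilon^3)$, its deviation from the identity is linear in the area bivector of this loop in normal coordinates. For the curve \eqref{eq:rect}, the enclosed signed area is $\pm\int_0^{2P}\theta_s\cos\theta\intd s=0$. So the area bivector is $O(\varepsilon^2|\zeta|+\varepsilon^3)$, and \eqref{eq:wJ} follows.
\end{proof}

\section{A finite dimensional reduction}\label{sec:reduction}

\subsection{Chains of waves along a polygon}

Fix $r>0$ less than half the injectivity radius of $M$, and let $m\geq3$. We regard $X=(X_i)_{i\in\ZZ/m\ZZ}\in M^m$ with $\ell_i:=\operatorname{dist}(X_i,X_{i+1})<r$ as a geodesic polygon $c_X\colon\RR/m\ZZ\to M$, whose $i$-th edge is parametrized with constant speed on $[i,i+1]$. Let $\xi_i^-$ and $\xi_i^+$ be the incoming and outgoing unit tangents at $X_i$. Let $\sU$ be the open set of polygons with $0<\ell_i<r$ and $\langle\xi_i^-,\xi_i^+\rangle>0$ for all $i$. On $\sU$ we consider
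\begin{equation*}
L:=\sum_i\ell_i,\qquad G:=\sum_i\frac1{\ell_i}.
\end{equation*}
Their gradients with respect to $X_i$ are
\begin{equation}\label{eq:grads}
\grad_iL=\xi_i^--\xi_i^+,\qquad \grad_iG=\ell_i^{-2}\xi_i^+-\ell_{i-1}^{-2}\xi_i^- .
\end{equation}
Hence the critical points of $G$ are the closed geodesics divided into equal parts. Moreover, $|\dd L|\leq C|\dd G|$, since $|a\xi-b\xi'|^2\geq ab|\xi-\xi'|^2$ for unit vectors $\xi,\xi'$ and $a,b>0$.

For unit vectors $p\neq-p'$, let $\rho(p,p')$ be the rotation which maps $p$ to $p'$ and fixes all vectors orthogonal to both. Gluing the normal bundles of the edges by $\rho(\xi_i^-,\xi_i^+)$ gives a bundle $\nu_X$ over $\RR/m\ZZ$ with a metric connection. At a vertex, we represent its fiber by the normal space of the outgoing edge.

Let $n$ be a large integer. A \emph{polarization} of $X$ is a family $w=(w_k)_{k\in\ZZ/mn\ZZ}$ of unit vectors $w_k\in\nu_X|_{k/n}$. Its \emph{twist} is
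\begin{equation*}
\sT:=n\sum_k|w_{k+1}-w_k|^2,
\end{equation*}
where consecutive vectors are compared by parallel transport in $\nu_X$. We fix a compact domain with corners $B\subset\sU$ and set
\begin{equation*}
\sM_n:=\big\{(X,w):X\in B,\ \sT<n^{1/4}\big\},\qquad K:=(n\alpha_0)^2 .
\end{equation*}
From now on, constants may depend on $M$, $\lambda$, $m$ and $B$, but not on $n$.

\begin{defn}
A \emph{chain} over $(X,w)$ consists of $mn$ waves, the $k$-th of which leads from a node $(x_k,J_k,e_k,\eta_k)$ to a node $(x_{k+1},J_{k+1}^-,e_{k+1}^-,\eta_{k+1}^-)$. We require that $x_{in}=X_i$, that $J_k^-=J_k$ unless $n$ divides $k$, that $x_k$ is close to $c_X(k/n)$, and that
\begin{equation}\label{eq:match}
e_k=\rho(p_k^-,p_k)\,e_k^-=\rho(\xi,p_k)\,w_k ,
\end{equation}
where $\xi$ is the outgoing unit tangent of $c_X$ at $k/n$.
\end{defn}

Thus $\eta$ may jump at every node, while $J$ may jump only at the vertices. To each node we assign the vector $u:=n\alpha_0\varepsilon p$, so that $J=Ku/|u|^3$. For a variation of chains, let $\sigma_k$ be the component of $\delta e_k$ orthogonal to $p_k$ and $e_k$, and let $|\sigma|:=\max_k|\sigma_k|$.

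\begin{lem}\label{lem:chain}
For large $n$, there is a chain over each $(X,w)\in\sM_n$, depending smoothly on $(X,w)$, such that the following holds.
\begin{enumerate}[1.]
\item The pair $(x_k,u_k)$ lies within $O(1/n)$ of $(c_X,\dot c_X)(k/n)$, and
\begin{equation}\label{eq:zeta}
C^{-1}\sT-C\leq n\sum_k|\zeta_k|^2\leq C\sT+C .
\end{equation}
\item The quantities $\delta X$ and $(\sigma_k)_k$ are linear coordinates on each tangent space of $\sM_n$, and
\begin{equation}\label{eq:derivs}
|\delta x_k|+|\delta u_k|+|\delta u_k^-|\leq C|\delta X|+Cn^{-7/8}|\sigma|,\qquad |\delta\zeta_k|\leq C\big(|\delta X|+|\sigma|\big).
\end{equation}
\item Let $t_i:=(n\alpha_0)^{-1}\sum_{in\leq k<(i+1)n}\alpha(|\zeta_k|)$. Up to errors $O(\sqrt{1+\sT})$, the waves along the $i$-th edge have total energy $Kt_i^2/\ell_i$, and
\begin{equation}\label{eq:forces}
J_{in}=Kt_i^2\ell_i^{-2}\,\xi_i^+,\qquad J^-_{(i+1)n}=Kt_i^2\ell_i^{-2}\,\xi_{i+1}^- .
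\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Step 1: Shooting.}
Choose each $u_{in}$ in a ball of small fixed radius $r_0$ around $\ell_i\xi_i^+$. We construct the waves along the $i$-th edge successively. Suppose that $(x_k,u_k)$ is known and lies within $O(r_0)$ of $(c_X,\dot c_X)(k/n)$. Then \eqref{eq:match} determines $e_k$, and \eqref{eq:match} at $k+1$ is an equation for $\zeta_k$. For the last wave of the edge, this equation involves $p_{(i+1)n}$ and $e_{(i+1)n}$, which we transport from $X_{i+1}$ to the endpoint of the wave.

We have $|w_{k+1}-w_k|\leq n^{-3/8}$. By \eqref{eq:we} and the implicit function theorem, there is a unique small solution $\zeta_k$. It is a smooth function of
\begin{equation}\label{eq:data}
x_k,\ u_k,\ w_k,\ w_{k+1},\ X,\ u_{(i+1)n}
\end{equation}
with uniformly bounded derivatives. (For $d=2$ the equation holds automatically.) Since $x$, $u$ and the edge parameter change by $O(1/n)$ along a wave,
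\begin{equation}\label{eq:stepsize}
C^{-1}|w_{k+1}-w_k|-C/n\leq|\zeta_k|\leq C|w_{k+1}-w_k|+C/n .
\end{equation}
For the last wave there is an additional error. It is bounded by a multiple of the distance of $(x_k,u_k)$ and $u_{(i+1)n}$ from their values on the polygon, and is thus $O(r_0)$. In particular, $\sum_k|\zeta_k|\leq C\sqrt{1+\sT}\leq Cn^{1/8}$.

By Lemma~\ref{lem:wave}, the map $(x_k,u_k)\mapsto(x_{k+1},u_{k+1}^-)$ differs from the geodesic flow at time $1/n$ by $n^{-1}f_1+n^{-2}f_2$. Here $f_1$ and $f_2$ are smooth, uniformly in $n$, and $f_1$ vanishes to second order at $\zeta_k=0$. The sum of these perturbations over $k$ is $O(1/n)$. The sum of their first derivatives with respect to \eqref{eq:data} is
\begin{equation}\label{eq:c1}
O\Big(n^{-1}\sum_k|\zeta_k|+n^{-1}\Big)=O(n^{-7/8}).
\end{equation}
By the discrete Gronwall lemma, the construction continues to the end of each edge. Moreover, the map which sends $(u_{in})_i$ to the $m$ endpoints differs from $(\exp_{X_i}u_{in})_i$ by $O(1/n)$ in $C^0$ and by $O(n^{-7/8})$ in $C^1$. Hence exactly one choice of $(u_{in})_i$ makes these endpoints equal to $(X_{i+1})_i$. This defines the chain, and it depends smoothly on $(X,w)$.\smallskip

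\textit{Step 2: Proof of 1.\ and 2.}
For this choice, $(x_k,u_k)$ deviates from the polygon by $O(1/n)$. So \eqref{eq:stepsize} also holds for the last waves, and \eqref{eq:zeta} follows. By \eqref{eq:c1} and implicit differentiation, \eqref{eq:derivs} holds with $\max_k|\delta w_k|$ in place of $|\sigma|$. By \eqref{eq:match}, $\sigma_k$ is an isometric image of the normal part of $\delta w_k$, up to $O(|\delta X|+|\delta x_k|+|\delta u_k|)$. For $\delta X=0$, the map $(\delta w_k)_k\mapsto(\sigma_k)_k$ is therefore $O(n^{-7/8})$-close to an isometry of the maximum norms. This proves 2.\smallskip

\textit{Step 3: Proof of 3.}
By \eqref{eq:wx} and \eqref{eq:wJ}, the $k$-th step agrees with the geodesic flow at time $\alpha(|\zeta_k|)/(n\alpha_0)$ up to $O(n^{-1}|\zeta_k|^3+n^{-2}|\zeta_k|+n^{-3})$. From \eqref{eq:zeta} we get $\sum_k|\zeta_k|^3\leq Cn^{-9/8}$. So these errors add up to $O(n^{-2}\sqrt{1+\sT})$. To this accuracy, $\exp_{X_i}(t_iu_{in})=X_{i+1}$. To the same accuracy it follows that
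\begin{equation*}
u_{in}=\frac{\ell_i}{t_i}\xi_i^+,\qquad u^-_{(i+1)n}=\frac{\ell_i}{t_i}\xi_{i+1}^-,\qquad |u_k|=\frac{\ell_i}{t_i}\quad\text{along the edge.}
\end{equation*}
Now use $J=Ku/|u|^3$, $\varepsilon^{-1}=n\alpha_0/|u|$ and \eqref{eq:wE}.
\end{proof}

\subsection{The reduced energy}

Using the chains of Lemma~\ref{lem:chain}, we define $A\colon\sM_n\to\RR$ by
\begin{equation*}
A:=\sum_k\sE_\lambda(k\text{-th wave})+\sum_i\big\langle q_{in},\,p_{in}-p_{in}^-\big\rangle .
\end{equation*}
The second sum compensates for the term $\langle q,\delta p\rangle$ in \eqref{eq:boundary}. We call $(X,w)$ \emph{fiber critical} if $w$ is a critical point of $A(X,\cdot)$. At such a point, $\dd A$ can be regarded as a covector at $X$.

\begin{prop}\label{prop:reduced}
For large $n$, the following holds.
\begin{enumerate}[1.]
\item On $\sM_n$, we have $C^{-1}\sT-C\leq A-KG\leq C\sT+C$.
\item At every fiber critical point,
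\begin{equation}\label{eq:gradest}
|\dd A-K\,\dd G|\leq C(1+\sT)\,|\dd G|+C\sqrt{1+\sT}.
\end{equation}
\item At every critical point of $A$, the chain is a smooth closed $\lambda$-elastica.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:zeta}, $|\zeta_k|\leq Cn^{-3/8}$. So the second sum in $A$ is bounded, by \eqref{eq:q}. The expansion of $\alpha$ shows that $\sum_iK(t_i^2-1)/\ell_i$ is comparable to $n\sum_k|\zeta_k|^2$. Thus 1.\ follows from Lemma~\ref{lem:chain}.\smallskip

\textit{Step 1: The differential of $A$.}
We denote the jumps by $[J]_i:=J_{in}-J_{in}^-$ and $[\eta]_k:=\eta_k-\rho(p_k^-,p_k)\eta_k^-$, and we set
\begin{equation*}
D_J:=n^{-2}\max_i|[J]_i|,\qquad D_\eta:=\sum_k|[\eta]_k|,\qquad h:=1+\max_k\big(|\eta_k|+|\eta_k^-|\big).
\end{equation*}
Then $D_J\leq C$ and $h\leq Cn^{5/8}$. At a vertex, $|p-p^-|+|\varepsilon/\varepsilon^--1|\leq CD_J$. Each wave solves \eqref{eq:EL}, so \eqref{eq:firstvar} and \eqref{eq:boundary} yield
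\begin{equation*}
\begin{split}
\delta A={}&\sum_i\langle[J]_i,\delta X_i\rangle+\sum_k\big(\langle\eta_k^-,\delta e_k^-\rangle-\langle\eta_k,\delta e_k\rangle\big)\\
&+\sum_k\langle q_k^--q_k,\delta p_k^-\rangle+\sum_i\langle\delta q_{in},p_{in}-p_{in}^-\rangle .
\end{split}
\end{equation*}
If $n$ does not divide $k$, the $k$-th term of the second sum is $-\langle[\eta]_k,\sigma_k\rangle$. At a vertex there is an additional term containing the derivative of $\rho(p^-,p)$. For $p^-=p$, this derivative maps $p^\perp$ into $\RR p$ and does not contribute. So the additional term is $O\big(hD_J(|\delta p|+|\delta p^-|)\big)$. Next, \eqref{eq:q} and \eqref{eq:derivs} give
\begin{equation*}
\sum_k|q_k^--q_k|\leq C\frac{h^2}{n^2}\big(D_\eta+hD_J\big),\qquad |\delta q_k|\leq C\frac{h^2}{n}\big(|\delta X|+|\sigma|\big).
\end{equation*}
Since $h/n\leq Cn^{-3/8}$, we arrive at
\begin{equation}\label{eq:dA}
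\begin{split}
\Big|\delta A-\sum_i\langle[J]_i,\delta X_i\rangle&+\sum_k\langle[\eta]_k,\sigma_k\rangle\Big|\\
&\leq C\big(hD_J+D_\eta\big)\big(|\delta X|+n^{-3/8}|\sigma|\big).
\end{split}
\end{equation}

\textit{Step 2: Fiber critical points.}
Let $(X,w)$ be fiber critical. In \eqref{eq:dA}, take $\delta X=0$ and $\sigma_k=[\eta]_k/|[\eta]_k|$, with $\sigma_k=0$ if $[\eta]_k=0$. For large $n$, this gives
\begin{equation}\label{eq:Deta}
D_\eta\leq Cn^{-3/8}hD_J .
\end{equation}
Taking $\sigma=0$ instead, we then obtain
\begin{equation}\label{eq:dAbase}
\delta A=\sum_i\langle[J]_i,\delta X_i\rangle+O\big(hD_J|\delta X|\big).
\end{equation}
If $\dd A=0$, then $n^2D_J\leq ChD_J$. Hence $D_J=0$, and $D_\eta=0$ by \eqref{eq:Deta}. So every wave ends at the node where the next one starts. The chain is then a periodic solution of \eqref{eq:system}, which proves 3.\smallskip

\textit{Step 3: The gradient estimate.}
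By \eqref{eq:weta}, the numbers $|\eta_k|$ and $|\eta_k^-|$ differ from each other by at most $C+D_\eta$. By \eqref{eq:zeta}, the smallest of them is at most $C\sqrt{1+\sT}$. At a fiber critical point, \eqref{eq:Deta} thus implies first $h\leq C\sqrt{1+\sT}\leq Cn^{1/8}$ and then $D_\eta\leq C$. Therefore $|\eta_k|^2=|\eta_0|^2+O(h)$ for all $k$. Along the $i$-th edge, $|\zeta_k|^2=|\eta_k|^2|u_k|^2/K$ and $|u_k|=\ell_i+O(1/n)$. The expansion of $\alpha$ now gives
\begin{equation*}
Kt_i^2\ell_i^{-2}=K\ell_i^{-2}+\frac{P}{2\alpha_0}|\eta_0|^2+O(h).
\end{equation*}
The middle term does not depend on $i$. So \eqref{eq:grads}, \eqref{eq:forces} and \eqref{eq:dAbase} yield
\begin{equation*}
\dd A=K\,\dd G-\frac{P}{2\alpha_0}|\eta_0|^2\,\dd L+O(h).
\end{equation*}
As $|\dd L|\leq C|\dd G|$, this proves \eqref{eq:gradest}.
\end{proof}

\section{Existence of closed elasticae}\label{sec:existence}

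\subsection{A nontrivial homology class}

All homology groups have coefficients in $\ZZ/2\ZZ$. The next lemma selects the domain $B$. It is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:block}
There are $m\geq3$, a compact domain with corners $B\subset\sU$, a face $B^+$ of $B$ and a smooth vector field $Y$ on $B$ with the following properties.
\begin{enumerate}[1.]
\item We have $\dd G(Y)<0$ on $\partial B$.
\item The field $Y$ points strictly outward across $B^+$. To each of the other faces, it is either everywhere tangent or everywhere strictly inward.
\item We have $H_*(B,B^+)\neq0$.
\end{enumerate}
\end{lem}

We fix these objects. For a space lying over $B$, the superscript $+$ denotes its part over $B^+$.

\begin{lem}\label{lem:cycle}
Let $M$ be oriented. There is $\sT_0$ such that, for all large $n$, every set $\sN$ with $\{\sT\leq\sT_0\}\subset\sN\subset\sM_n$ satisfies $H_*(\sN,\sN^+)\neq0$.
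\end{lem}

\begin{proof}
Let $\sP$ be the space of pairs $(X,w)$, where $X\in B$ and $w$ is a continuous unit section of the oriented bundle $\nu_X$. We first show that $H_*(\sP,\sP^+)\neq0$. For $d=2$, $\sP$ consists of two copies of $B$. For $d\geq3$, evaluation of $w$ at $0$ gives fibrations $\sP\to\sP_0\to B$. The second has fiber $\mathbb S^{d-2}$, and the fiber of the first is homotopy equivalent to the loop space $\Omega\mathbb S^{d-2}$.

Suppose that the fiber of a fibration is path connected and has homology of dimension at most one in each degree. Then the coefficient systems in the Serre spectral sequence are trivial, and the lowest nonzero relative homology group of the base survives. This applies to $\sP_0\to B$ if $d\geq3$ and to $\sP\to\sP_0$ if $d\geq4$. For $d=3$, the map $\sP\to\sP_0$ is, up to fiberwise homotopy equivalence, an infinite cyclic covering. Its exact sequence
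\begin{equation*}
H_l(\sP,\sP^+)\to H_l(\sP_0,\sP_0^+)\to H_{l-1}(\sP,\sP^+)
\end{equation*}
again shows that $H_*(\sP,\sP^+)\neq0$.

Fix a singular relative cycle representing a nonzero class. Its sections form a compact family. We replace them by their piecewise spherical interpolations on a fixed fine subdivision. This does not change the class and makes the sections uniformly Lipschitz. Sampling them at the points $k/n$ gives a relative cycle in $\{\sT\leq\sT_0\}$, with $\sT_0$ independent of $n$. Spherical interpolation also defines a map $(\sN,\sN^+)\to(\sP,\sP^+)$. For large $n$, sampling followed by interpolation is uniformly close to the identity on our family, and hence fiberwise homotopic to it. So the sampled cycle is nontrivial in $(\sN,\sN^+)$.
\end{proof}

\subsection{A substitute for the \L ojasiewicz inequality}

We use the following case of Yomdin's quantitative Sard theorem, see \cite{Yo} and \cite[Chapter~9]{YC}.

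\begin{thm}[Yomdin]\label{thm:yomdin}
Let $g$ be a real function of class $C^l$ on a closed ball in $\RR^D$. There is $C$ such that for all $0<t\leq1$, the set $g(\{|\dd g|\leq t\})$ can be covered by at most $Ct^{-D/l}$ intervals of length $t$.
\end{thm}

Let $s_0$ and $s_1$ be the minimum and the maximum of $G$ on $B$.

\begin{lem}\label{lem:omega}
For large $n$, there is a smooth function $\omega\colon[s_0,s_1]\to[0,\infty)$ such that
\begin{equation*}
\omega(G(X))\geq\min\big\{K,|\dd G(X)|^{-1}\big\}\quad\text{for all }X\in B,\qquad \int_{s_0}^{s_1}\omega\leq Cn^{1/10}.
\end{equation*}
\end{lem}

\begin{proof}
Since $G$ is smooth near $B$, Theorem~\ref{thm:yomdin} in finitely many charts shows that $G(B\cap\{|\dd G|\leq t\})$ has measure at most $Ct^{19/20}$ for $t\leq1$. Let $\omega_0(s)$ be the maximum of $\min\{K,|\dd G|^{-1}\}$ on $B\cap\{G=s\}$, and $\omega_0(s)=0$ if this set is empty. Then
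\begin{equation*}
\int_{s_0}^{s_1}\omega_0=\int_0^K\big|\{\omega_0\geq v\}\big|\intd v\leq C+C\int_1^Kv^{-19/20}\intd v\leq CK^{1/20}.
\end{equation*}
The function $\omega_0$ is bounded and upper semicontinuous. So it has a smooth majorant whose integral is larger by at most $1$.
\end{proof}

\subsection{Proof of existence and multiplicity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to a double cover, we may assume that $M$ is oriented. Let $n$ be large.\smallskip

\textit{Step 1: Flattening the leading term.}
By Proposition~\ref{prop:reduced}, there is $\psi_0\geq1$, independent of $n$, such that $A-KG\leq\psi_0$ on $\{\sT\leq\sT_0\}$. For a constant $C_1\geq1$ to be chosen below, let $\psi$ be the solution on $[s_0,s_1]$ of
\begin{equation*}
-\psi'=\varphi:=\min\big\{K,\ C_1\big(\psi+\omega\sqrt\psi\,\big)\big\},\qquad \psi(s_1)=\psi_0 .
\end{equation*}
Then $\psi\geq\psi_0$ and $-(\sqrt\psi)'\leq\frac{C_1}2(\sqrt\psi+\omega)$. Gronwall's lemma and Lemma~\ref{lem:omega} give $\psi\leq C(C_1)\,n^{1/5}$. In particular, $\varphi\geq C_1\psi$ for large $n$. We define the $C^1$-function
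\begin{equation*}
F:=A-KG-\psi(G)\qquad\text{and the set}\qquad\sN:=\{F\leq0\}\subset\sM_n .
\end{equation*}
On $\sN$, Proposition~\ref{prop:reduced} gives $1+\sT\leq C\psi(G)$, which is less than $\frac12n^{1/4}$ for large $n$. Hence $\sN$ is compact. It contains $\{\sT\leq\sT_0\}$, so $H_*(\sN,\sN^+)\neq0$ by Lemma~\ref{lem:cycle}.

From now on, $\psi$, $\varphi$ and $\omega$ are evaluated at $G(X)$. We have $\dd F=\dd A-K\,\dd G+\varphi\,\dd G$. At fiber critical points in $\sN$, \eqref{eq:gradest} becomes
\begin{equation}\label{eq:dF}
|\dd F-\varphi\,\dd G|\leq C_0\big(\psi\,|\dd G|+\sqrt\psi\,\big),
\end{equation}
where $C_0$ depends neither on $n$ nor on $C_1$. We fix $C_1>C_0$ so large that $C_1|\dd G(Y)|>C_0(|\dd G|+1)|Y|$ on $\partial B$. Then $\dd F(Y)<0$ at all fiber critical points in $\sN$ which lie over $\partial B$.\smallskip

\textit{Step 2: The function $F$ has a critical point in $\sN$.}
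Suppose not. Then at every point of $\sN$ there is a tangent vector on which $\dd F$ is negative. Over $\partial B$, this vector can be chosen to project to $Y$. At fiber critical points this was shown in Step 1. At all other points, we add a suitable vector tangent to the fiber to any lift of $Y$.

We extend these vectors to local vector fields. Those based over $\partial B$ are extended as lifts of $Y$, and the others are used only away from $\partial B$. A partition of unity gives a smooth field $V$ near $\sN$ with $\dd F(V)<0$ on $\sN$, which projects to $Y$ over $\partial B$. By Lemma~\ref{lem:block}, a trajectory of $V$ can leave $\sN$ only through $\sN^+$. As $\sN$ is compact, every trajectory does so in finite time. The exit is transversal, so the exit time is continuous. Thus $\sN$ deformation retracts onto $\sN^+$, in contradiction to $H_*(\sN,\sN^+)\neq0$.\smallskip

\textit{Step 3: This point is critical for $A$.}
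A critical point of $F$ is fiber critical. Assume that $\varphi<K$ there. Then $\varphi=C_1(\psi+\omega\sqrt\psi)$ and $\omega<K$. So $\omega\,|\dd G|\geq1$ by Lemma~\ref{lem:omega}, and
\begin{equation*}
\varphi\,|\dd G|\geq C_1\big(\psi\,|\dd G|+\sqrt\psi\,\big).
\end{equation*}
This contradicts \eqref{eq:dF}. Hence $\varphi=K$, and $\dd A=\dd F=0$. By Proposition~\ref{prop:reduced}, we have found a closed $\lambda$-elastica with $N=mn$ waves for every large $n$.\smallskip

\textit{Step 4: The limit $n\to\infty$.}
At these critical points, \eqref{eq:gradest} gives $K|\dd G|\leq Cn^{1/4}$. So a subsequence of the polygons converges to a critical point of $G$ in $B$. This is a closed geodesic of some length $\ell>0$, divided into $m$ equal parts. The elasticae converge to it uniformly by Lemma~\ref{lem:chain}. Moreover, $\zeta_k\to0$ and $N\varepsilon_k\to\ell/\alpha_0$, uniformly in $k$. By Lemma~\ref{lem:wave}, the length tends to $2P\ell/\alpha_0$ and $\sE/N^2$ tends to $\alpha_0^2/\ell$. This is \eqref{eq:asymp}. In particular, $\max|\kappa|\to\infty$. Since $\max|\kappa|$ does not change under coverings, infinitely many of these curves are geometrically distinct and are not geodesics.
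\end{proof}

\section{Further consequences}\label{sec:further}

\subsection{Homotopy classes and embeddedness}

\begin{prop}
Let $M$ be orientable and not simply connected. Then the curves in Theorem~\ref{thm:main} can be chosen in any given nontrivial free homotopy class. Alternatively, they can be chosen to be embedded.
\end{prop}

\begin{proof}
In Appendix~\ref{sec:app}, we may restrict attention to a union of nontrivial free homotopy classes and take for $c$ the least length in this union. Then \eqref{eq:window} holds in degree zero. The limit geodesic lies in this union and has length at most $c_+$. Taking a single class proves the first claim.

For the second claim, take all nontrivial classes. The shortest noncontractible closed geodesics are embedded. By compactness, so is the limit geodesic if $c_+$ is close enough to $c$. By Lemma~\ref{lem:chain}, two waves can then meet only if their indices differ by a bounded amount modulo $N$. After rescaling, any bounded number of consecutive waves is $C^1$-close to an arc of the curve \eqref{eq:rect}. This curve is embedded, since its $p$-component is strictly increasing.
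\end{proof}

\subsection{Willmore tori}

We use the reduction from invariant tori to curves found in \cite{Pi} and \cite{Ba}.

\begin{proof}[Proof of Corollary~\ref{cor:willmore}]
Let $V$ generate the action, with period $2\pi$. After dividing the metric by $|V|^2$, the field $V$ is a unit Killing field, and its orbits are geodesics. The orbit space $M$ is a closed Riemannian surface. The function $\lambda:=|\nabla V|^2$, taken in the Hilbert--Schmidt norm, descends to $M$.

A closed curve $\gamma$ in $M$ lifts to an invariant immersed torus. Identify $T$ and $\kappa$ with their horizontal lifts. Then $\mathrm{II}(T,T)=\kappa$, $\mathrm{II}(V,V)=0$ and $\mathrm{II}(T,V)=\nabla_TV$. As $\nabla V$ is skew-symmetric on the horizontal plane, $2|\nabla_TV|^2=\lambda$. Hence $|\mathrm{II}^\circ|^2=\frac12|\kappa|^2+\lambda$ and $\int|\mathrm{II}^\circ|^2=2\pi\sE_\lambda(\gamma)$.

At an invariant torus, the $L^2$-gradient of $\int|\mathrm{II}^\circ|^2$ is an invariant normal field. So it vanishes as soon as $\gamma$ is a $\lambda$-elastica. Theorem~\ref{thm:main} provides a sequence of such tori with unbounded mean curvature.
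\end{proof}

\appendix

\section{Details for the choice of polygons}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
\textit{Step 1: An essential length.}
Let $\Lambda M$ be the free loop space, and identify $M$ with the constant loops. We recall why $H_*(\Lambda M,M)\neq0$, cf.\ \cite{LF}. If $\pi_1(M)\neq1$, this holds in degree zero. Otherwise, $\Omega M$ has nontrivial reduced homology, since $H_d(M)\neq0$. Its lowest nonzero group survives in the spectral sequence of the fibration $\Lambda M\to M$ relative to the section $M$.

We pass to broken geodesics, see \cite[\S16]{Mi} and \cite{Kl}. Let $\widetilde L:=(m\sum_i\ell_i^2)^{1/2}$. For $b<r\sqrt m$, the set $\{\widetilde L\leq b\}\subset M^m$ is compact and is a deformation retract of the corresponding energy sublevel of $\Lambda M$. The nonconstant critical points of $\widetilde L$ in it are the closed geodesics divided into equal parts. Hence, for large $m$, there are regular values $0<a<b<r\sqrt m$ with $H_*(\{\widetilde L\leq b\},\{\widetilde L\leq a\})\neq0$.

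Regular values are dense by Sard's theorem. By repeated subdivision and the exact sequence of a triple, we find a critical value $c>0$ and regular values $c_-<c<c_+$, arbitrarily close to $c$, such that
\begin{equation}\label{eq:window}
H_*\big(\{\widetilde L\leq c_+\},\{\widetilde L\leq c_-\}\big)\neq0 .
\end{equation}

\textit{Step 2: Product coordinates.}
On $\sU$, let $y_i:=\ell_i/L-1/m$, so that $y$ takes values in the hyperplane $\{\sum_iy_i=0\}$. Let $Z_i$ be the vector field which moves only $X_i$, with velocity $\xi_i^-+\xi_i^+$. It lengthens the incoming edge and shortens the outgoing edge at the same positive rate. Thus $Z_1,\dots,Z_{m-1}$ preserve $L$, and $\dd y$ maps them to a basis of the hyperplane. It follows that $Q:=\{y=0\}$ is a submanifold of $\sU$, and that the critical points of $L|_Q$ are the zeros of $\beta:=\sum_i|\xi_i^+-\xi_i^-|^2$.

Let $\beta_0\in(0,1)$ be a regular value of $\beta$ on the manifold $Q\cap\{L=c,\ \beta>0\}$. For small $\tau>0$, the set
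\begin{equation*}
Q_1:=Q\cap\{\beta\leq\beta_0,\ |L-c|\leq\tau\}
\end{equation*}
is compact, and $\dd L$, $\dd\beta$ are independent on $TQ$ along its side $\{\beta=\beta_0\}$. Choose a smooth field $Y_0$ on $Q_1$ which is tangent to this side, vanishes where $\beta=0$, and satisfies $\dd L(Y_0)>0$ elsewhere.

We lift the rays from $y=0$ by means of $Z_1,\dots,Z_{m-1}$. This gives coordinates $Q_1\times\DD\subset\sU$, where $\DD$ is a small closed ball in the variable $y$. In these coordinates, $L$ does not depend on $y$, and
\begin{equation*}
\widetilde L=L\sqrt{1+m|y|^2},\qquad G=\frac1L\sum_i\frac1{y_i+1/m}.
\end{equation*}
Both functions increase strictly along rays in $\DD$. We take $\DD$ so small that $\widetilde L<c-\tau/2$ wherever $L=c-\tau$. Then we choose $c_\pm$ as in \eqref{eq:window} with $|c_\pm-c|<\tau/2$ and set
\begin{equation*}
Q_0:=Q_1\cap\{c_-\leq L\leq c_+\},\qquad B:=Q_0\times\DD,\qquad B^+:=B\cap\{L=c_+\},
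\end{equation*}
and $Y:=Y_0-y\partial_y$. On $\partial B$ we have $\beta>0$ or $y\neq0$. This gives properties 1.\ and 2.\smallskip

\textit{Step 3: Homology.}
The critical points of $\widetilde L$ with values in $[c_-,c_+]$ lie in the interior of $Q_1\times\DD$. So there is a smooth field on $\{c_-\leq\widetilde L\leq c_+\}$ which equals $-Y_0-y\partial_y$ on $Q_1\times\DD$ and strictly decreases $\widetilde L$ away from the critical points. We stop its flow at the level $c_-$. The flow preserves the set
\begin{equation*}
W:=\{\widetilde L\leq c_-\}\cup\big((Q_1\times\DD)\cap\{\widetilde L\leq c_+\}\big),
\end{equation*}
and it carries $\{\widetilde L\leq c_+\}$ into $W$ in finite time. We use \v Cech cohomology, for which excision holds for all compact pairs. Excision and the contraction of $\DD$ give
\begin{equation*}
\begin{split}
H^*\big(\{\widetilde L\leq c_+\},\{\widetilde L\leq c_-\}\big)&\cong H^*\big(W,\{\widetilde L\leq c_-\}\big)\\
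&\cong H^*\big(Q_1\cap\{L\leq c_+\},Q_1\cap\{L\leq c_-\}\big)\\
&\cong H^*\big(Q_0,Q_0\cap\{L=c_-\}\big).
\end{split}
\end{equation*}
These groups are nonzero by \eqref{eq:window}. The side $Q_0\cap\{\beta=\beta_0\}$ is a product with $[c_-,c_+]$, so it may be added to the subspace in the last group. Lefschetz duality now yields $H_*(Q_0,Q_0\cap\{L=c_+\})\neq0$, which is property 3.
\end{proof}

\end{document}
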